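\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fkb}{\mathfrak b}
\newcommand{\fkg}{\mathfrak g}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\rmH}{\mathrm H}
\newcommand{\eps}{\varepsilon}

\title[Lipman's conjecture on adjoints of powers of ideals]{Lipman's conjecture on adjoints of powers of ideals in regular local rings}
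\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lipman conjectured that $\adj(I^{n+1})=I\adj(I^n)$ for every ideal $I$ of a regular local ring and every $n\ge \ell(I)-1$. We prove that an excellent regular local ring has this property exactly when its dimension is at most three or its residue characteristic is zero. Every other regular local ring contains integrally closed $\m$-primary ideals for which the equality fails with $n$ arbitrarily large. We also settle Lipman's vanishing conjecture, and show that adjoints are not subadditive in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $(A,\m)$ denotes a regular local ring of dimension $d>0$ with residue field $k$. It need not contain a field. For a nonzero ideal $I$ of $A$ we write $\overline I$ for its integral closure, $\ell(I)$ for its analytic spread, and $\adj(I)$ for its adjoint in the sense of Lipman \cite{L}. The definition is recalled in Section 2. For smooth varieties, $\adj(I)$ is the multiplier ideal of $I$.

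In 1994 Lipman \cite[(1.6)]{L} conjectured that
\begin{equation}\label{skoda}
\adj(I^{n+1})=I\adj(I^n)
\end{equation}
for all $n\ge \ell(I)-1$. Over $\mathbb C$ this is now known as Skoda's theorem. He derived the equality from a second conjecture \cite[(2.2)]{L}, on the vanishing of cohomology. Our aim is to determine the rings in which these conjectures hold. Let us call $Y\to\Spec A$ a \emph{principalization} of $I$ if it is a finite composite of blow-ups along regular centers and $I\cO_Y$ is invertible. Let $\omega_Y$ be its relative dualizing sheaf. The answer is the following.

\begin{thm}\label{main}
If $A$ is excellent, the following four conditions are equivalent.
\begin{enumerate}
\item[$(1)$] Equality \eqref{skoda} holds for all nonzero proper ideals $I$ and all $n\ge\ell(I)-1$.
\item[$(2)$] There is an integer $n_0$ such that \eqref{skoda} holds for all integrally closed $\m$-primary ideals $I$ and all $n\ge n_0$.
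\item[$(3)$] $\rmH^i(Y,I\omega_Y)=(0)$ for all $i>0$, all nonzero ideals $I$, and all principalizations $Y$ of $I$.
\item[$(4)$] $d\le 3$ or $\ch k=0$.
\end{enumerate}
Each of $(1)$, $(2)$, and $(3)$ implies $(4)$ even if $A$ is not excellent.
\end{thm}

Conditions (1) and (3) are the two conjectures. Condition (2) is much weaker than (1), so Theorem \ref{main} also says that no bound depending only on $A$ can take the place of $\ell(I)-1$.

The cases in which (1) and (3) were established at the outset are these.

\begin{thm}[Lipman and Cutkosky, \cite{L}]
Conditions $(1)$ and $(3)$ hold if $d\le2$, or if $A$ is essentially of finite type over a field of characteristic zero.
\end{thm}

Murayama's vanishing theorem \cite{Mu} extends the second case to excellent $\mathbb Q$-algebras. In arbitrary characteristic, adjoints of monomial ideals were computed by H\"ubl and Swanson \cite{HS}, following Howald \cite{Ho}. Kummini and Masuti \cite{KM} obtained \eqref{skoda} in dimension three for $\m$-primary ideals with a pseudo-rational normalized blow-up. In characteristic $p$ the analogue of \eqref{skoda} for test ideals is true \cite{HT}. To our knowledge, no counterexample to either conjecture was known. The new parts of Theorem \ref{main} are the negative answer for $d\ge4$ and the positive answer for $d=3$.

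The negative part can be stated explicitly as follows.

\begin{cor}\label{cor}
Suppose that $d\ge4$ and $\ch k>0$, as for $A=\F_p[[x,y,z,w]]$ or $A=\mathbb Z_p[[x,y,z]]$. For every integer $n_0$ there are an integrally closed $\m$-primary ideal $I$ and an integer $n\ge n_0$ such that $\adj(I^{n+1})\ne J\adj(I^n)$ for every ideal $J\subseteq I$.
\end{cor}

Adjoints satisfy $\adj(IJ)\subseteq\adj(I)\adj(J)$ over $\mathbb C$ \cite{DEL}, and H\"ubl and Swanson \cite{HS} proved special cases of this in arbitrary regular rings. Example \ref{ex} shows that it fails in every positive characteristic.

The construction has a parallel in work of Goto and Iai \cite{GI}. For a standard parameter ideal $\q$ of a $d$-dimensional ring $R$ of depth one, they compare the filtrations $\{\kappa_n\}$ and $\{\omega_n\}$ that describe the canonical modules of the Rees algebras over $R$ and over its $(S_2)$-ification $\widetilde R$. These agree up to degree $d-1$, while $\kappa_d/\omega_d$ is dual to $\widetilde R/R$ \cite[Lemma 4.9]{GI}. Thus the gap between a ring and an overring forces a late generator of the canonical filtration: $\kappa_d\ne\q\kappa_{d-1}$. The adjoints $\adj(I^n)=\rmH^0(Y,I^n\omega_Y)$ form a filtration of the same kind. A regular ring has no such gap, but ours comes from the coordinate ring of a finite set in an exceptional plane.

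An earlier idea supplies the finite set. Cascini and Tanaka \cite{CT} found that the $\F_p$-rational points and lines of the plane violate Kawamata--Viehweg vanishing. We enlarge this violation by a covering of large degree. The fractional exponents it requires are produced by adding powers of further parameters to the ideal, a device familiar from Howald's formula.

The paper is arranged as follows. Section 2 collects estimates for adjoints and treats dimension three. Section 3 constructs the plane configuration and the late generator. In Section 4 we transfer that generator to the adjoints of an ideal of $A$. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 5.

\section{Adjoints and prime divisors}

Let $B$ be a regular local ring. A \emph{prime divisor} of $B$ is a valuation $v$ of its fraction field, with value group $\mathbb Z$, whose ring $V$ contains $B$ and is essentially of finite type over $B$. Put $\alpha_B(v)=v(J_{V/B})+1$, where $J_{V/B}$ is the Jacobian ideal. Then
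$$
\adj(I)=\{g\in B\mid v(g)+\alpha_B(v)>v(I)\text{ for all prime divisors }v\}.
$$
This ideal depends only on $\overline I$ and increases with $I$.

We use the following facts from \cite[Section 1]{L}. The ring $V$ is obtained from the localization of $B$ at the center of $v$ by finitely many quadratic transforms. Next, let $B'$ be a local ring of the blow-up of an ideal generated by $h$ members of a regular system of parameters, and let $e$ generate the extension of that ideal to $B'$. If $B'\subseteq V$, then
\begin{equation}\label{chain}
\alpha_B(v)=\alpha_{B'}(v)+(h-1)v(e).
\end{equation}
Consequently $e^{h-1}\adj(I)\subseteq\adj(IB')$. Finally, $\adj(I)=\rmH^0(Y,I\omega_Y)$ for every principalization $Y$ of $I$.

The first two lemmas are known. One will be used to put elements into adjoints, and the other to keep them out.

\begin{lem}\label{lower}
If $t_1,\dots,t_h$ is part of a regular system of parameters of $B$, then $\alpha_B(v)\ge\sum_iv(t_i)$ for every prime divisor $v$.
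\end{lem}

\begin{proof}
Localize at the center of $v$, discard the $t_i$ of value zero, and extend the sequence. We may thus assume that $V$ dominates $B$ and that $h=\dim B$. We use induction on the number of quadratic transforms from $B$ to $V$. If $B=V$, both sides equal $1$.

Otherwise let $v(t_1)$ be the least value, and let $B'$ be the local ring of $B[t_2/t_1,\dots,t_h/t_1]$ dominated by $V$. The element $t_1$ and the nonunits among the $t_i/t_1$ are part of a regular system of parameters of $B'$. Hence $\alpha_{B'}(v)\ge v(t_1)+\sum_{i\ge2}v(t_i/t_1)$, and \eqref{chain} finishes the proof.
\end{proof}

\begin{lem}\label{upper}
Let $t_1,\dots,t_h,w_1,\dots,w_r$ be a regular system of parameters of $B$, and let $\beta,N,n$ be positive integers. Put
$$
J=(t_1,\dots,t_h)^\beta+(w_1^N,\dots,w_r^N)\quad\text{and}\quad B_0=B/(w_1,\dots,w_r).
$$
If $I\subseteq\overline J$ and $g\in\adj(I^n)$, then the image $g_0$ of $g$ in $B_0$ satisfies
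$$
\ord_{B_0}(g_0)+h>(n-r/N)\beta.
$$
Moreover, $\overline J$ contains the $\beta$-th power of the maximal ideal of $B$ when $\beta\ge N$.
\end{lem}

\begin{proof}
By \cite[Theorem 4.1]{HS}, the adjoint of an ideal generated by monomials in a regular system of parameters is generated by those monomials whose exponent, increased by $(1,\dots,1)$, lies in the interior of the Newton polyhedron. Therefore a generator of $\adj(J^n)$ that has degree $\nu$ and involves no $w_j$ satisfies $(\nu+h)/\beta+r/N>n$. This gives the inequality. If $\beta\ge N$, then $J$ contains the $\beta$-th power of each parameter, and the last assertion follows.
\end{proof}

We next recall Lipman's passage from vanishing to \eqref{skoda}. For a principalization $Y$ one has $\rmH^i(Y,\omega_Y)=(0)$ for $i>0$, by the usual computation for a blow-up along a regular center. For indeterminates $\mathbf t$, let $A(\mathbf t)=A[\mathbf t]_{\m A[\mathbf t]}$. This is a faithfully flat extension of $A$. Principalizations, their cohomology, and analytic spreads are preserved by this extension.

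\begin{lem}[\cite{L}]\label{koszul}
Let $Y$ be a principalization of a nonzero proper ideal $I$. If $\rmH^i(Y,I^j\omega_Y)=(0)$ for all $i,j>0$, then \eqref{skoda} holds for all $n\ge\ell(I)-1$.
\end{lem}

\begin{proof}
Passing to $A(t)$, we may assume that $I$ has a reduction generated by $\ell=\ell(I)$ elements. These generate $I\cO_Y$, so their Koszul complex gives an exact sequence
$$
0\to I^{n+1-\ell}\omega_Y\to\cdots\to(I^n\omega_Y)^{\oplus\ell}\to I^{n+1}\omega_Y\to0.
$$
No term has higher cohomology. Hence the last map is surjective on global sections.
\end{proof}

We close this section with the positive result.

\begin{prop}\label{three}
Suppose that $A$ is excellent and $d\le3$. Then $\rmH^i(Y,I\omega_Y)=(0)$ for all $i>0$ and every principalization $Y$ of a nonzero ideal $I$.
\end{prop}

\begin{proof}
Write $I=(f_1,\dots,f_s)$. Put $A'=A(t_1,\dots,t_s)$, $Y'=Y\times_AA'$, and $L=I\cO_{Y'}$. Let $D\subseteq Y'$ be the zero scheme of the section $\sum t_if_i$ of $L$. If $D$ is empty, then $L$ is trivial and we are done.

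The same equation defines a vector subbundle of $Y\times\mathbb A^s$ over $Y$, and $D$ is a localization of it. Hence $D$ is regular and integral, and its generic point lies over the generic point of $Y$. It follows that $D$ maps birationally onto a closed subscheme of $\Spec A'$ of dimension at most two. So $D$ is proper and birational over the excellent normal domain $\rmH^0(D,\cO_D)$, which has dimension at most two.

For a regular scheme that is proper and birational over such a domain, the dualizing sheaf has no higher cohomology. This is the Grauert--Riemenschneider theorem for surfaces, valid in every characteristic \cite[Theorem 2.3]{L78}. The adjunction sequence
$$
0\to\omega_{Y'}\to\omega_{Y'}\otimes L\to\omega_D\to0
$$
now gives $\rmH^i(Y',\omega_{Y'}\otimes L)=(0)$ for $i>0$. The assertion follows by faithful flatness.
\end{proof}

\section{Plane curves and a late generator}

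In this section $k$ is any field of characteristic $p>0$, and $\kappa$ is a positive integer prime to $p$. We set $\mu=p+1$, $S=k[X_1,X_2,X_3]$, and $\PP^2=\operatorname{Proj}S$.

\begin{lem}\label{curves}
There are forms $G_1,G_2,G_3\in\F_p[X_1,X_2,X_3]$ of degree $\kappa$, without a common zero in $\PP^2$, with the following properties. Every nontrivial $\F_p$-linear combination of them defines a smooth curve. Two nonproportional combinations define curves that meet transversally.
\end{lem}

\begin{proof}
Let $\theta_1,\theta_2,\theta_3$ be a basis of $\F_{p^3}$ over $\F_p$. The Moore determinant $\det(\theta_j^{p^i})$ is nonzero, so the linear forms $U_i=\sum_j\theta_j^{p^i}X_j$ $(i=0,1,2)$ are independent. For $\theta\in\F_{p^3}$ put
$$
G(\theta)=\theta U_0^\kappa+\theta^pU_1^\kappa+\theta^{p^2}U_2^\kappa.
$$
This form has coefficients in $\F_p$ and is $\F_p$-linear in $\theta$. For $\theta\ne0$ it defines a Fermat curve, which is smooth since $p\nmid\kappa$. The forms $G_j=G(\theta_j)$ have no common zero, again by the Moore determinant.

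Let $\theta,\theta'$ be independent over $\F_p$. The $2\times2$ minors of the matrix with rows $(\theta^{p^i})_i$ and $(\theta'^{p^i})_i$ are, up to sign, the conjugates of $\theta\theta'^p-\theta^p\theta'\ne0$. Hence no $U_i$ vanishes at a common zero of $G(\theta)$ and $G(\theta')$. Their Jacobian matrix with respect to the $U_i$ therefore has rank two at such a point.
\end{proof}

Fix such forms, and let $\phi=(G_1:G_2:G_3):\PP^2\to\PP^2$. Let $C_\lambda=\{G_\lambda=0\}$ run over the inverse images of the $p^2+p+1$ lines defined over $\F_p$. We put
$$
F=\prod_\lambda G_\lambda,\qquad f=\deg F=(p^2+p+1)\kappa,\qquad\Gamma=\phi^{-1}(\PP^2(\F_p)).
$$
Each point of $\Gamma$ lies on exactly $\mu$ of the curves $C_\lambda$, and any other point lies on at most one. Near each of its points, $\Gamma$ is the intersection of two transversal curves, so it is geometrically reduced. The point $P=(0:0:1)$ belongs to $\Gamma$, because $\phi$ is defined over $\F_p$.

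Let $I_\Gamma\subseteq S$ be the ideal of $\Gamma$. We compare the ring $R=S/I_\Gamma$ with its overring $\widetilde R=\bigoplus_{\nu\ge0}\rmH^0(\cO_\Gamma(\nu))$.

\begin{lem}\label{gap}
Put $\nu_0=(2p+1)\kappa-3$. Then $[\widetilde R/R]_{\nu_0}\ne(0)$.
\end{lem}

\begin{proof}
The scheme $\Gamma$ is defined by the maximal minors of the matrix with rows $(G_1,G_2,G_3)$ and $(G_1^p,G_2^p,G_3^p)$. By the Hilbert--Burch theorem these minors generate $I_\Gamma$, and there is a resolution
\begin{equation}\label{HB}
0\to S(-(p+2)\kappa)\oplus S(-(2p+1)\kappa)\to S(-(p+1)\kappa)^3\to I_\Gamma\to0.
\end{equation}
Sheafify and twist by $\nu_0$. The left term then contains $\cO(-3)$ as a summand, while the middle term $\cO(p\kappa-3)^3$ has no higher cohomology. Thus $[\widetilde R/R]_{\nu_0}=\rmH^1(\mathcal I_\Gamma(\nu_0))\ne(0)$.
\end{proof}

The next result converts this gap into a generator of high degree.

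\begin{prop}\label{late}
Suppose that $\kappa\ge2$, and let $s$ be an integer with $f/\mu\le s<\nu_0$. For $\nu>s$, let $M_\nu$ be the space of forms of degree $\nu$ that vanish on $\Gamma$ and have order at least $\nu-s$ at $P$. Then
$$
M_{\nu+1}\ne X_1M_\nu+X_2M_\nu\quad\text{for some }\nu\ge\nu_0+1.
$$
\end{prop}

\begin{proof}
We may assume that $k$ is algebraically closed. Put $T=k[X_1,X_2]$, $E=\bigoplus_{i=0}^sTX_3^i$, and $\Gamma'=\Gamma\setminus\{P\}$. For $\nu>s$, the space $E_\nu$ consists of the forms of degree $\nu$ with order at least $\nu-s$ at $P$. So $M_\nu$ is the degree $\nu$ part of the $T$-module $M=\operatorname{Ker}(E\to S/I_{\Gamma'})$. Since $P\notin\Gamma'$, the $T$-module $E/M$ has positive depth. Hence $M$ is free over $T$.

We claim that $\dim_k[E/M]_\nu=\#\Gamma'$ for $\nu\gg0$. The curves $C_\lambda$ are irreducible of degree at least two, so by B\'ezout's theorem a line contains at most $f/\mu\le s$ points of $\Gamma$. Fix $Q\in\Gamma'$. For each point of $\Gamma'$ off the line $PQ$, take the line joining it to $P$. For each point of $\Gamma'\setminus\{Q\}$ on $PQ$, take a line through it that misses $Q$. At most $s$ of these lines miss $P$, so the product of their equations lies in $E$. This product vanishes at every point of $\Gamma'$ except $Q$. Multiplying by powers of a linear form in $T$ that is nonzero at $Q$, we obtain the claim.

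Suppose that the assertion is false. Then $M$ is generated in degrees at most $\nu_0+1$. As $M$ and $E$ are free, $\dim_kM_\nu$ and $\dim_kE_\nu$ are linear functions of $\nu$ for $\nu\ge\nu_0$. The claim therefore holds already for $\nu=\nu_0$. All forms in $E_{\nu_0}$ vanish at $P$, and $X_3^{\nu_0}$ does not. So $S_{\nu_0}\to\widetilde R_{\nu_0}$ is surjective, contrary to Lemma \ref{gap}.
\end{proof}

\section{Preliminary results for the filtration $\{\adj(I^n)\}$}

In this section we assume that $d\ge4$ and $\ch k=p>0$. Put $r=d-3$, and choose a regular system of parameters $x_1,x_2,x_3,w_1,\dots,w_r$ of $A$. Let $h\ge r$ be an integer prime to $p$. With $\mu=p+1$, we set
$$
\eps=\frac1{\mu^3},\qquad c=\frac2\mu+\eps,\qquad a=\mu^3(1-c),\qquad N=r\mu^3,\qquad\kappa=h\mu^3.
$$
We apply Section 3 with this $\kappa$. The numbers $a$ and $cf$ are positive integers, and
\begin{equation}\label{cbounds}
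\eps<c<1,\qquad 2+2\eps<c\mu<3.
\end{equation}
Put $s=cf-4$. Since $cf/\kappa=2p+3/\mu-p/\mu^3$ and $\mu\ge3$, we have
\begin{equation}\label{slack}
\nu_0-s=\kappa\left(1-\frac3\mu+\frac p{\mu^3}\right)+1\ge ph+1.
\end{equation}
Also $s\ge 2f/\mu-4\ge f/\mu$. Thus Proposition \ref{late} applies to $s$.

A \emph{lift} of a form in $S$ is obtained by replacing $X_i$ with $x_i$ and lifting the nonzero coefficients to $A$. Let $g_\lambda$ be a lift of $G_\lambda$, and put $\n=(x_1,x_2,x_3)$. We define
$$
\fkg_\lambda=(g_\lambda)+\m\n^\kappa,\qquad\p=(x_1,x_2)+\m\n,\qquad\fkb=\p\prod_\lambda\fkg_\lambda^a,
$$
and
$$
I=\fkb+(w_1^N,\dots,w_r^N).
$$
The ideal $I$ is $\m$-primary. Put $b=af+1$, and note that $b\ge N$. For $n\ge1$, let
$$
m_n=(an-1)f+n+1+s.
$$
Then $m_{n+1}=m_n+b$. Writing $t=n-\eps=n-r/N$, we have
\begin{equation}\label{numerics}
at=an-1+c,\qquad tb=m_n+3-\eps.
\end{equation}

Let $Y_1$ be the blow-up of $\n$. Its closed fiber is $\PP^2$. For a point $\xi\in\PP^2$, closed or not, put $B=\cO_{Y_1,\xi}$ and let $\m_B$ be its maximal ideal. Choose $e\in\{x_1,x_2,x_3\}$ with $\n B=eB$. Then $\m B=(e,w_1,\dots,w_r)B$ and $B/\m B=\cO_{\PP^2,\xi}$. So $e,w_1,\dots,w_r$, together with lifts of a regular system of parameters of $\cO_{\PP^2,\xi}$, form a regular system of parameters of $B$. With $l_\lambda=g_\lambda/e^\kappa$ we have
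\begin{equation}\label{local}
\fkg_\lambda B=e^\kappa(l_\lambda B+\m B),\qquad\p B=e\bigl((x_1/e,x_2/e)B+\m B\bigr).
\end{equation}
The second factors are the ideals of $C_\lambda$ and of $P$.

Let $A_0=A/(w_1,\dots,w_r)$. Its associated graded ring is $S$. If the image $g_0\in A_0$ of $g\in A$ has order at least $\nu$, we denote its class in $S_\nu$ by $\ini_\nu(g)$. We first bound the adjoints from above.

\begin{lem}\label{out}
The following assertions hold.
\begin{enumerate}
\item[$(1)$] If $g\in\overline I$, then $\ord g_0\ge b$ and $\ini_b(g)\in F^a\cdot(kX_1+kX_2)$.
\item[$(2)$] If $g\in\adj(I^n)$, then $\ord g_0\ge m_n$ and $\ini_{m_n}(g)\in F^{an-1}M_{n+1+s}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\xi\in\PP^2$, put $o_\xi=a\ord_\xi F$ if $\xi\ne P$, and $o_P=a\mu+1$. By \eqref{local}, $\fkb B\subseteq\m_B^{b+o_\xi}$.

The ring $B_0=B/(w_1,\dots,w_r)B$ is the local ring at $\xi$ of the blow-up of the closed point of $A_0$. When $\xi$ is the generic point of $\PP^2$, the function $\ord_{B_0}$ restricts to the order function of $A_0$. For any $\xi$, if $\ord g_0\ge\nu$ and $H=\ini_\nu(g)\ne0$, then
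\begin{equation}\label{orders}
\ord_{B_0}(g_0)\le\nu+\ord_\xi H,
\end{equation}
because $g_0/e^\nu$ reduces modulo $e$ to a local equation of $H$.

(1) The element $g_0$ is integral over $\fkb B_0$, so $\ord_{B_0}(g_0)\ge b+o_\xi$ for every $\xi$. The generic point gives $\ord g_0\ge b$. By \eqref{orders}, $\ord_\xi\ini_b(g)\ge o_\xi$ for all $\xi$. Hence $\ini_b(g)$ is $F^a$ times a linear form that vanishes at $P$.

(2) By \eqref{chain}, $e^2g\in\adj(I^nB)$. Put $i=\dim\cO_{\PP^2,\xi}$. Lemma \ref{upper}, applied with $\beta=b+o_\xi\ge N$, yields
$$
\ord_{B_0}(g_0)+2+(i+1)>t(b+o_\xi).
$$
At the generic point this reads $\ord g_0>m_n-\eps$, by \eqref{numerics}. So $\ord g_0\ge m_n$.

Let $H=\ini_{m_n}(g)$, and assume that $H\ne0$. By \eqref{numerics} and \eqref{orders},
$$
\ord_\xi H>to_\xi-i-\eps.
$$
At the generic point of $C_\lambda$ the right side is $an-2+c-\eps>an-2$. Therefore $H=F^{an-1}H_1$ for a form $H_1$ of degree $n+1+s$. For $\xi\in\Gamma\setminus\{P\}$ we get
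$$
\ord_\xi H_1>c\mu-2-\eps>0,
$$
and at $P$ we get
$$
\ord_PH_1>t+c\mu-2-\eps=n+(c\mu-2-2\eps)>n.
$$
Thus $H_1\in M_{n+1+s}$.
\end{proof}

The next lemma shows that the bound in (2) is attained.

\begin{lem}\label{in}
Let $u$ be a lift of a form in $M_{n+1+s}$. Then
$$
g=u\prod_\lambda g_\lambda^{an-1}\in\adj(I^n).
$$
\end{lem}

\begin{proof}
Let $v$ be a prime divisor of $A$. We must show that
$$
\Delta=v(g)+\alpha_A(v)-nv(I)>0.
$$
This is clear if $v(I)=0$. So we assume that $v(\m)>0$. Let $\xi\in\PP^2$ be the center of $v$ on $Y_1$, and put
$$
u'=u/e^{n+1+s},\qquad\gamma_\lambda=\min\{v(l_\lambda),v(\m)\},\qquad\pi=v(\p)-v(e).
$$
Then $\gamma_\lambda=0$ unless $\xi\in C_\lambda$, and $\pi=0$ unless $\xi=P$.

Number the curves through $\xi$ so that $v(l_1)\ge v(l_2)\ge\cdots$. Let $\Lambda$ be the sum of the first two of these values, or of all of them if there are fewer than two. Since the curves are smooth and pairwise transversal, \eqref{chain} and Lemma \ref{lower} give
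$$
\alpha_A(v)\ge3v(e)+\sum_jv(w_j)+\Lambda.
$$
We have $v(I)\le v(\fkb)$ and $v(I)\le Nv(w_j)$ for each $j$. As $n=t+r/N$, it follows from \eqref{local} that
$$
nv(I)\le t\Bigl(bv(e)+\pi+a\sum_\lambda\gamma_\lambda\Bigr)+\sum_jv(w_j).
$$
Finally,
$$
v(g)\ge m_nv(e)+(an-1)\sum_\lambda\gamma_\lambda+v(u').
$$
Combining these three inequalities with \eqref{numerics}, we obtain
$$
\Delta\ge\eps v(e)+\bigl(v(u')-t\pi\bigr)+\Bigl(\Lambda-c\sum_\lambda\gamma_\lambda\Bigr).
$$

Suppose that $\xi\notin\Gamma$. Then $\pi=0$ and at most one curve passes through $\xi$. Both brackets are nonnegative, so $\Delta\ge\eps v(e)>0$.

Suppose that $\xi\in\Gamma$, and put $\rho=v(\m_B)$. For $2\le\lambda\le\mu$ we have $\m_B=(l_1,l_\lambda)B+\m B$, whence $\gamma_\lambda=\rho$. Since $v(l_1)\ge v(l_2)\ge\rho$, the inequalities \eqref{cbounds} give
$$
c\sum_\lambda\gamma_\lambda\le cv(l_1)+c(\mu-1)\rho\le v(l_1)+(c\mu-1)\rho<\Lambda+\rho.
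$$
It remains to see that $v(u')-t\pi\ge\rho$. If $\xi\ne P$, then $\pi=0$ and $u'\in\m_B$. If $\xi=P$, then $\pi=\rho$, $u'\in\m_B^{n+1}$, and $t<n$. Thus $\Delta>0$ in both cases.
\end{proof}

\begin{thm}\label{fail}
There is an integer $n>ph$ such that $\adj(I^{n+1})\not\subseteq\overline I\adj(I^n)$.
\end{thm}

\begin{proof}
Choose $\nu$ as in Proposition \ref{late}, and put $n=\nu-s-1$. By \eqref{slack}, $n\ge\nu_0-s>ph$. Take $H\in M_{\nu+1}\setminus(X_1M_\nu+X_2M_\nu)$. By Lemma \ref{in} there is $g\in\adj(I^{n+1})$ with
$$
\ini_{m_{n+1}}(g)=F^{a(n+1)-1}H.
$$
On the other hand, $m_{n+1}=b+m_n$. So Lemma \ref{out} shows that $\ini_{m_{n+1}}$ maps $\overline I\adj(I^n)$ into $F^{a(n+1)-1}(X_1M_\nu+X_2M_\nu)$. Hence $g\notin\overline I\adj(I^n)$.
\end{proof}

To treat the vanishing conjecture we need one more fact. General principalization theorems are not available here, so we argue directly.

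\begin{lem}\label{princ}
The ideal $I$ has a principalization.
\end{lem}

\begin{proof}
On $Y_1$, the exceptional divisor and the divisors $w_j=0$ form a simple normal crossing divisor whose deepest stratum is $\PP^2$. Blow up $\Gamma$. The strict transforms of the $C_\lambda$ are then regular and disjoint, and we blow them up as well. Each center has normal crossings with the total transform of the divisor, which therefore keeps simple normal crossings.

By \eqref{local}, the ideals $\p$ and $\fkg_\lambda$ have become invertible. So $I$ is now a finite sum of invertible ideals supported on a simple normal crossing divisor. Such a sum becomes invertible after finitely many blow-ups along intersections of two components. This is Goward's algorithm \cite{Go}, which is combinatorial and makes no use of a ground field.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Corollary \ref{cor}]
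Choose $h\ge\max\{r,n_0\}$ prime to $p$, and let $I$ and $n$ be as in Theorem \ref{fail}. The powers of $I$ and of $\overline I$ have the same adjoints. Hence $\overline I$ and $n$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $(1)\Rightarrow(2)$ is clear, since $\ell(I)\le d$. The implication $(2)\Rightarrow(4)$ follows from Corollary \ref{cor}.

$(3)\Rightarrow(4)$. Suppose that $d\ge4$ and $\ch k>0$. Take the ideal $I$ of Section 4 with $h\ge d$. By Lemma \ref{princ} it has a principalization $Y$, which is also a principalization of each power of $I$. If (3) held, Lemma \ref{koszul} would give \eqref{skoda} for all $n\ge d-1$. This contradicts Theorem \ref{fail}. Excellence has not been used so far.

$(4)\Rightarrow(3)$. For $d\le3$ this is Proposition \ref{three}. If $\ch k=0$, then $A$ is a $\mathbb Q$-algebra. In that case \cite[Theorem A]{Mu} gives $\rmH^i(Y,\omega_Y\otimes L)=(0)$ for $i>0$, whenever $Y$ is regular, proper and birational over $A$ and $L$ is a globally generated invertible sheaf. We apply it to $L=I\cO_Y$.

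$(4)\Rightarrow(1)$. Every nonzero ideal of the excellent ring $A$ has a principalization. This is classical for $d\le2$. It is due to Cossart and Piltant for $d=3$ (\cite[Proposition 4.4]{CP1}; see also \cite[Section 4]{CP2}), and to Hironaka \cite{Hi} for $\ch k=0$. Since (3) holds, (1) follows from Lemma \ref{koszul}.
\end{proof}

We end with the example on subadditivity announced in the introduction. It needs only the case $\kappa=1$ of Section 3.

\begin{ex}\label{ex}
Let $k$ be a field containing $\F_{p^3}$, let $S=k[x_1,x_2,x_3]$, and let $A$ be the localization of $S[w]$ at the origin. Let $F$ be the product of the equations of all lines in $\PP^2$ defined over $\F_p$. Let $\q\subseteq S$ be the ideal of a $k$-point $Q$ that lies on none of these lines. Put $I=(F^{p-1},w^{p+1})A$ and $J=\q^2A$. Then
$$
\adj(IJ)\not\subseteq\adj(I)\adj(J).
$$
\end{ex}

\begin{proof}
Such a point exists: take as its coordinates a basis of $\F_{p^3}$ over $\F_p$. We use Section 3 with $\kappa=1$ and $G_i=x_i$, so that $\Gamma=\PP^2(\F_p)$.

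Tensor the resolution of $S/I_\Gamma$ given by \eqref{HB} with the polynomial ring $S/\q$ in one variable. In degree $2p$, the three terms of the resulting complex have dimensions $1$, $3$, and $1$. Hence
$$
(\q\cap I_\Gamma)/\q I_\Gamma=\operatorname{Tor}_1^S(S/I_\Gamma,S/\q)
$$
is nonzero in degree $2p$. Choose a form $g\in\q\cap I_\Gamma$ of degree $2p$ with $g\notin\q I_\Gamma$.

We first show that $F^{p-2}g\notin\adj(I)\adj(J)$. The $\q$-adic valuation gives $\adj(J)\subseteq\q A$. Let $g_0$ be the image modulo $w$ of an element of $\adj(I)$. Apply Lemma \ref{upper}, with $N=\mu$, at the primes generated by $w$ and the ideal of one of the lines or of a point of $\Gamma$. We find that $g_0$ has order at least $p-2$ along each line, and order greater than $p^2-p-2=(p-2)\mu$ at each point. Thus $g_0\in F^{p-2}I_\Gamma A/wA$, where we regard $S$ as a subring of $A/wA$. Since $g\notin\q I_\Gamma$, our assertion follows.

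Now let $v$ be a prime divisor of $A$ with $v(IJ)>0$. We have
$$
v(I)\le\frac p\mu v(F^{p-1})+\frac1\mu v(w^\mu)=\Bigl(p-2+\frac2\mu\Bigr)v(F)+v(w).
$$
Let $e$ be one of the $x_i$ of least value. Let $F'$, $g'$, and $\q'$ be obtained by dividing each form by the power of $e$ equal to its degree. Let $\xi$ be the image in $\PP^2$ of the center of $v$ on the blow-up of $(x_1,x_2,x_3)$. By \eqref{chain} and Lemma \ref{lower},
$$
\alpha_A(v)\ge3v(e)+v(w)+\Lambda,
$$
where $\Lambda$ is the sum of the values $v(L/e)$ over any set of at most two independent linear forms $L$ vanishing at $\xi$. Since $(2/\mu)\deg F=2p+2/\mu$, it suffices to prove that
$$
\Bigl(1-\frac2\mu\Bigr)v(e)+v(g')+\Lambda>\frac2\mu v(F')+2v(\q').
$$
There are four cases.
\begin{itemize}
\item If $\xi\in\Gamma$, take the two of largest value among the $\mu$ lines through $\xi$. Then $\Lambda\ge(2/\mu)v(F')$, $v(\q')=0$, and $v(g')>0$.
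\item If $\xi=Q$, take generators of $\q$. Then $\Lambda\ge2v(\q')$, $v(F')=0$, and $v(g')>0$.
\item If $\xi$ lies on exactly one of the lines, take that line. Then $\Lambda=v(F')>0$ and $v(\q')=0$.
\item Otherwise the right side is zero, and $v(e)>0$ because $v(IJ)>0$.
\end{itemize}
The inequality holds in each case, so $F^{p-2}g\in\adj(IJ)$.
\end{proof}

\end{document}
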